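\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\Gamma}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\OL}{{\rm O}^{+}(L)}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\pcd}{\operatorname{pcd}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}

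\begin{document}

\title[Cohomological dimension of integral models]
{Cohomological dimension of integral models of orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cohomological dimension of orthogonal Shimura varieties
in positive and mixed characteristic.
For a lattice of signature $(2,n)$ and Witt index $2$,
the integral canonical model at any prime of good reduction
has coherent cohomological dimension $n-2$, and so has each of its fibers.
For the period space of polarized $K3$ surfaces the value is $17$.
We also prove an Artin-type vanishing theorem with the same bound,
and the algebraicity of formal modular forms over arbitrary coefficient rings.
The proof descends to products of modular curves
along the zeros of cuspidal Borcherds products.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

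The \textit{cohomological dimension} $\cd(X)$ of a scheme $X$ is the largest $i$
such that $H^{i}(X,\cF)\ne 0$ for some quasi-coherent sheaf $\cF$.
It is $0$ for an affine variety and equals the dimension for a projective variety.
Since the work of Hartshorne \cite{Ha}, it has served to locate
an open variety between these two extremes.
An upper bound for it restricts complete subvarieties,
and forces formal functions at infinity to be algebraic.

For the classical moduli spaces, to find this number is a long-standing problem.
Looijenga's conjecture predicts the value $g-2$ for $\mathcal{M}_{g}$ (see \cite{RV}),
and Grushevsky \cite{Gr} asked for the value for $\mathcal{A}_{g}$.
The same question arises for the moduli of polarized $K3$ surfaces,
and for Shimura varieties in general.
Over $\C$ one can be guided by reduction theory,
which gives the cohomological dimension of the arithmetic group (\cite{BS}).
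In characteristic $p$ there is no such uniformization,
and cohomological dimension is known to be sensitive to the characteristic.

In this paper we solve the problem for Shimura varieties of orthogonal type,
at every prime of good reduction.
Let $L$ be an even lattice of signature $(2,n)$ with $n\geq 2$.
We assume that $L$ has Witt index $2$, which is automatic when $n\geq 5$.
Let $p$ be a prime, possibly $2$.
We say that $L$ is \textit{good at} $p$ if $p$ does not divide
$\det(L)$ (when $n$ is even) or $\det(L)/2$ (when $n$ is odd).
Then the Shimura variety of ${\rm GSpin}(L)$,
with hyperspecial level at $p$ and sufficiently small level outside $p$,
has a smooth canonical model $\cS$ over $\Zp$ of relative dimension $n$
(\cite{Ki}, \cite{KMP}).

\begin{theorem}\label{thm: main}
Let $L$ be of Witt index $2$ and good at $p$.

(1) For every nonzero $\Zp$-algebra $R$ we have
\begin{equation*}
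\cd(\cS_{R}) = n-2.
\end{equation*}

(2) Let $\Bbbk$ be an algebraically closed field of characteristic $p$ or $0$,
and $\Lambda$ be a finite field whose characteristic is invertible in $\Bbbk$.
For every perverse sheaf $P$ of $\Lambda$-modules on $\cS_{\Bbbk}$ we have
\begin{equation*}
H^{i}(\cS_{\Bbbk}, P)=0, \qquad i>n-2,
\end{equation*}
and this bound is sharp.
\end{theorem}

No tameness is required in (2).
It implies that a constructible sheaf with support of dimension $e$
has no cohomology in degree $>e+n-2$.
For polarized $K3$ surfaces of degree $2d$,
the theorem applies to the integral period space at every prime $p\nmid d$
and gives the value $17$ (\S \ref{ssec: K3}).

By duality, (1) turns into a statement on formal Fourier--Jacobi expansions.

\begin{corollary}\label{cor: formal}
Let $\bar{\cS}$ be a smooth projective toroidal compactification of $\cS$
with boundary divisor $B$, and $\cE$ be a vector bundle on $\bar{\cS}$.
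For every $\Zp$-algebra $R$, the map
\begin{equation*}
H^{0}(\bar{\cS}_{R}, \cE) \longrightarrow
\varprojlim_{m} H^{0}(\bar{\cS}_{R}, \, \cE/\cE(-mB))
\end{equation*}
is bijective.
\end{corollary}

\subsection*{The descent}

The complement of the zero divisor of a cusp form is affine.
Hence the passage from the Shimura variety to this divisor
lowers the cohomological dimension by at most $1$.
When the cusp form is a Borcherds product,
the divisor is the finite image of orthogonal Shimura varieties of dimension $n-1$,
and the process can be repeated.
We want to arrive, after $n-2$ steps, at products of two modular curves, which are affine.

For this, three things have to be arranged at each step.
The Borcherds product must be holomorphic and cuspidal.
\textit{Every} component of its divisor must have Witt index $2$:
a single Hilbert modular surface at the end would destroy the bound.
And every component must again have good reduction at $p$.
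In low dimension, the Witt index condition confines the divisor
to a very thin set of discriminants.

We meet these requirements by showing that any special divisor is contained in
the divisor of a \textit{holomorphic} Borcherds product
all of whose components are of the same rational and $p$-adic type
(Proposition \ref{prop: product}).
The source of this is a linear relation with positive coefficients
between the Fourier coefficients $c(m\ell^{2j})$ of elliptic cusp forms.
It exists because the Ramanujan--Petersson inequality is strict at most primes $\ell$.

\subsection*{Related works}

For $n=3$, the bound $\cd\leq 1$ reflects the classical fact that
$\mathcal{A}_{2}$ is the union of the affine variety $\mathcal{M}_{2}$
and the affine divisor of products of elliptic curves.
For the moduli of complex $K3$ surfaces,
van der Geer and Katsura \cite{GK} proved that complete subvarieties have dimension at most $17$,
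and Petersen \cite{Pe} deduced the vanishing of tautological cohomology in high degree from \cite{BS}.
Over $\C$, the case of local systems in Theorem \ref{thm: main} (2) also follows from \cite{BS}.
Convergence of formal Fourier--Jacobi series with complex coefficients has been proved
for various groups by Bruinier and Raum \cite{BR}, Aoki, Ibukiyama and Poor \cite{AIP},
Pollack \cite{Pol} and Raum \cite{Ra}, among others.
The point of Corollary \ref{cor: formal} is that it allows integral and torsion coefficients.

The use of Borcherds products to obtain quasi-affineness
goes back to Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPSB}.
Maulik \cite{Mau} expressed a multiple of the Hodge class by special divisors of a prescribed type,
and reduced this relation modulo $p$.
Closest to Proposition \ref{prop: product} are two theorems of Bruinier \cite{Br2}.
One gives a meromorphic product of nonzero weight with divisor in a prescribed infinite set.
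The other gives a holomorphic product vanishing on a given special divisor,
with no condition on the remaining zeros.
We need holomorphicity and control of the whole divisor at the same time.
Induction on the dimension through divisors of Borcherds products
is the method by which arithmetic volumes are computed in \cite{BBK}, \cite{Ho}, \cite{HMP}.

\subsection*{Further questions}

Three problems are not settled here.
\begin{enumerate}
\item What is the cohomological dimension at primes of bad reduction?
\item Can $\cS$ be covered by $n-1$ affine open sets?
Our argument normalizes the divisor at each step,
so it produces neither such a covering nor an affine stratification in the sense of \cite{RV}.
\item Does the formula ``dimension minus rational rank'' hold for
the integral models of other Shimura varieties?
\end{enumerate}

\subsubsection*{Organization}

In \S \ref{sec: Borcherds} and \S \ref{sec: model} we state
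what we use about Borcherds products and integral models,
and in \S \ref{sec: cd} we collect general properties of cohomological dimension.
The cusp forms are constructed in \S \ref{sec: cusp}.
Theorem \ref{thm: main} is proved in \S \ref{sec: proof}.
In \S \ref{sec: complements} we deduce Corollary \ref{cor: formal} and discuss $K3$ surfaces.


\section{Borcherds products}\label{sec: Borcherds}

This section concerns the theory over $\C$.
We fix an even lattice $L$ of signature $(2,n)$ with $n\geq 2$ and write $V=L\otimes\Q$.

\subsection{Modular varieties}\label{ssec: modular variety}

Let $\D=\D_{L}$ be one of the two components of
$\{ [z]\in \mathbb{P}(V_{\C}) \mid (z,z)=0,\ (z,\bar{z})>0 \}$.
The superscript $+$ on an orthogonal group indicates the stabilizer of $\D$.
By an \textit{arithmetic group} we mean a subgroup $\G$ of ${\rm O}^{+}(V)$ commensurable with $\OL$.
A \textit{modular form} of weight $k$ for $\G$ is a $\G$-invariant holomorphic section
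of $\mathcal{O}(-k)$ on $\D$, holomorphic also at the cusps.
When $k>0$, a power of it is a section of an ample line bundle on
the Baily--Borel compactification of $\G\backslash\D$.
If this section vanishes on the boundary, we speak of a \textit{cusp form}.

The boundary consists of finitely many curves and points,
indexed by the $\G$-orbits of isotropic planes and isotropic lines in $V$.
When $L$ has Witt index $2$, every isotropic line lies in an isotropic plane,
so the curves are dense in the boundary.

\subsection{Special divisors}\label{ssec: special divisor}

For $v\in V$ with $(v,v)<0$ we put $\D_{v}=\D\cap v^{\perp}$.
This is the domain attached to the lattice $L_{v}=L\cap v^{\perp}$ of signature $(2,n-1)$.
For $v\in L$ we write $(v,L)=\dv(v)\Z$ with $\dv(v)>0$.
The index of $\Z v\oplus L_{v}$ in $L$ is $|(v,v)|/\dv(v)$, and hence
\begin{equation}\label{eqn: det}
|\det(L_{v})| = |\det(L)| \cdot |(v,v)| \, / \dv(v)^{2}.
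\end{equation}

If an isotropic plane $J$ is orthogonal to $v$,
the boundary component of $\D$ attached to $J$ is at the same time a boundary component of $\D_{v}$.
So a modular form which vanishes on $\D_{v}$ vanishes on the boundary curve of $J$.

\subsection{Existence of Borcherds products}\label{ssec: obstruction}

Let $n\geq 3$ and $k=1+n/2$.
We denote by $S(L)$ the space of cusp forms of weight $k$ for ${\rm Mp}_{2}(\Z)$
with values in the Weil representation of $L(-1)$.
The components of $g\in S(L)$ are indexed by $\mu\in L^{\vee}/L$, and we write them as
\begin{equation*}
g_{\mu}(\tau)=\sum_{m>0} c_{g}(m,\mu)q^{m}, \qquad m\equiv -(\mu,\mu)/2 \bmod \Z.
\end{equation*}
We have $g_{\mu}=g_{-\mu}$.
For all sufficiently divisible $N$, each $g_{\mu}(N\tau)$ belongs to
the space $S_{k}(\G_{1}(N^{2}))$ of scalar-valued cusp forms
(in the sense of \cite{Sh} when $k\notin\Z$).
By McGraw \cite{Mc}, $S(L)$ has a basis with rational Fourier coefficients.

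The Heegner divisor of index $(m,\mu)$ is the locally finite sum
\begin{equation*}
H(m,\mu)=\sum_{\substack{w\in \mu+L \\ (w,w)=-2m}} \D_{w}.
\end{equation*}
The next statement combines \cite{Bo98} Theorem 13.3 with \cite{Bo99} Theorem 3.1 and \cite{Mc};
see also \cite{Br1} Chapter 3.
Passing to a multiple makes the weight integral
and removes the multiplier system, which has finite order.

\begin{theorem}[Borcherds]\label{thm: Borcherds}
Let $b(m,\mu)$ be nonnegative integers, almost all zero, such that
$\sum b(m,\mu)c_{g}(m,\mu)=0$ for every $g\in S(L)$.
Then a positive multiple of $\sum b(m,\mu)H(m,\mu)$ is the divisor of
a modular form for a finite-index subgroup of $\OL$.
\end{theorem}

If the divisor is nonzero, this form is nonconstant and so has positive weight.


\section{Integral models}\label{sec: model}

From now on the prime $p$ is fixed.
In this section $L$ is an even lattice of signature $(2,n)$, $n\geq 2$, which is good at $p$.

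\subsection{Canonical models}\label{ssec: canonical}

Goodness means that the quadratic form $(x,x)/2$ is nondegenerate over $\Zp$,
so that $G={\rm GSpin}(L\otimes\Zp)$ is a reductive group scheme (\cite{Co} Appendix C).
We consider level subgroups $K=G(\Z_{p})K^{p}$,
where $K^{p}<G(\A_{f}^{p})$ is compact open and sufficiently small.
The Shimura variety $\Sh_{K}$ with
\begin{equation*}
\Sh_{K}(\C)=G(\Q)\backslash (\D\sqcup\bar{\D})\times G(\A_{f})/K
\end{equation*}
is defined over $\Q$, and is of Hodge type by the Kuga--Satake construction.
Let $\cS=\cS_{K}$ be its integral canonical model over $\Zp$,
constructed by Kisin \cite{Ki} for $p>2$ and by Kim and Madapusi Pera \cite{KMP} for $p=2$.
We use the following facts.

\begin{itemize}
\item[(S1)]
$\cS_{K}$ is smooth and quasi-projective.
It is the normalization in $\Sh_{K}$ of a Siegel moduli scheme over $\Zp$,
and is independent of the Siegel embedding.
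Each $g\in G(\A_{f}^{p})$ induces an isomorphism $\cS_{gKg^{-1}}\simeq\cS_{K}$
(\cite{Ki} \S 2.3, \cite{KMP}).

\item[(S2)]
$\cS_{K}$ has a smooth projective toroidal compactification $\bar{\cS}_{K}$.
Its boundary is a relative Cartier divisor, in particular flat over $\Zp$
(\cite{MP2} Theorems 1 and 2).

\item[(S3)]
The Baily--Borel compactification has a normal, flat, projective model
$\cS_{K}^{\ast}\supset\cS_{K}$,
and there is a surjection $\bar{\cS}_{K}\to\cS_{K}^{\ast}$
which maps the boundary onto the boundary.
A power of the Hodge bundle extends to an ample line bundle $\omega$ on $\cS_{K}^{\ast}$
(\cite{MP2} Theorem 3 and \S 5.2).
\end{itemize}

On each component of the complex fiber,
the Hodge bundle of the Kuga--Satake family is a positive power of $\mathcal{O}(-1)$
(see, e.g., \cite{Mau} \S 5).
Hence a suitable power of any modular form of positive weight
is a section of a power of $\omega$ over the corresponding component of $\cS_{K,\C}^{\ast}$.

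\subsection{Connected components}\label{ssec: component}

Let $O\subset\C$ be a strict henselization of $\Zp$, and $E$ be its fraction field.
Thus $O$ is a discrete valuation ring with uniformizer $p$ and algebraically closed residue field.
By (S2), the Stein factorization of $\bar{\cS}_{K}$ is finite \'etale over $\Zp$,
and $\cS_{K}$ is dense in every fiber of $\bar{\cS}_{K}$.
Therefore both fibers of each connected component of $\cS_{K}\otimes O$ are geometrically irreducible.

We denote by $\cX(L,K)$ the component whose complex fiber is the image of $\D\times\{1\}$.
This fiber is $\G\backslash\D$ for an arithmetic group
\begin{equation*}
\G<{\rm O}^{+}(L\otimes\Zp).
\end{equation*}
Every component of $\Sh_{K}(\C)$ is the image of $\D\times\{g\}$
for some $g\in G(\A_{f}^{p})$ (\cite{Ki} Lemma 2.2.6).
So every component of $\cS_{K}\otimes O$ is isomorphic to some $\cX(L,gKg^{-1})$.

Let $\cX=\cX(L,K)$, let $\cX^{\ast}$ be the component of $\cS_{K}^{\ast}\otimes O$ containing it,
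and put $\partial\cX=\cX^{\ast}-\cX$.
By (S2) and (S3), $\partial\cX$ is the closure of its generic fiber.
In particular, both fibers of $\partial\cX$ have dimension $\leq 1$.

\subsection{Special divisors with good reduction}

\begin{lemma}\label{lem: finite}
Let $n\geq 3$, and $v\in V$ be a vector of negative norm such that $L_{v}$ is good at $p$.
For a suitable level $K'$ there is a finite morphism
\begin{equation*}
\cX(L_{v},K')\to\cX(L,K)
\end{equation*}
whose image over $\C$ is the image of $\D_{v}$.
\end{lemma}

\begin{proof}
The inclusion of Clifford algebras gives a closed immersion
$G'={\rm GSpin}(L_{v}\otimes\Zp)\to G$.
We take $K'=G'(\Z_{p})K'^{p}$ with $K'^{p}\subset K^{p}$,
and obtain a finite morphism $\Sh_{K'}\to\Sh_{K}$.
A Siegel embedding of $G$ restricts to one of $G'$.
By (S1), $\cS_{K'}$ and $\cS_{K}$ are then the normalizations of the same Siegel moduli scheme
in $\Sh_{K'}$ and $\Sh_{K}$.
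Hence $\Sh_{K'}\to\Sh_{K}$ extends to a finite morphism $\cS_{K'}\to\cS_{K}$.
We restrict its base change over $O$ to the component containing $\D_{v}\times\{1\}$.
\end{proof}


\section{Cohomological dimension}\label{sec: cd}

We need two rules, one for finite surjections and one for affine open sets,
in both the coherent and the \'etale setting.
They are standard (cf.~\cite{Ha} \S 1, \cite{RV} \S 2, \cite{BBD} \S 4.1),
and we include the short proofs.

\subsection{Quasi-coherent sheaves}

We put $\cd(\emptyset)=-1$.
If $Y\to X$ is an affine morphism, then clearly $\cd(Y)\leq\cd(X)$.

\begin{lemma}\label{lem: cd}
Let $X$ be a separated Noetherian scheme.

(1) If $f\colon Y\to X$ is finite and surjective, then $\cd(X)=\cd(Y)$.

(2) If $Z\subset X$ is a closed subscheme such that $U=X-Z$ is affine,
then $\cd(X)\leq\cd(Z)+1$.
\end{lemma}

\begin{proof}
(1) Let $c=\cd(Y)$.
It suffices to show that a coherent sheaf $\cF$ on $X$ has no cohomology in degree $>c$.
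By d\'evissage and Noetherian induction, we may assume that $X$ and $Y$ are integral
and that the claim holds for sheaves with smaller support.
We choose a coherent sheaf $\mathcal{M}$ on $Y$ and a map
$\mathcal{O}_{X}^{\oplus r}\to f_{\ast}\mathcal{M}$, $r>0$, which is generically bijective.
The sheaf $\mathcal{H}om(f_{\ast}\mathcal{M},\cF)$ is an $f_{\ast}\mathcal{O}_{Y}$-module,
so it has no cohomology in degree $>c$.
It maps to $\cF^{\oplus r}$ with kernel and cokernel of smaller support.
The claim for $\cF$ follows.

(2) Let $c=\cd(Z)$ and $j\colon U\to X$ be the inclusion.
For a quasi-coherent sheaf $\cF$ we have an exact sequence
\begin{equation*}
0\to\mathcal{K}\to\cF\to j_{\ast}j^{\ast}\cF\to\mathcal{Q}\to 0.
\end{equation*}
Here $\mathcal{K}$ and $\mathcal{Q}$ are filtered unions of
successive extensions of coherent $\mathcal{O}_{Z}$-modules,
so they have no cohomology in degree $>c$.
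Since $j$ and $U$ are affine, $j_{\ast}j^{\ast}\cF$ has no cohomology in degree $>0$.
Hence $\cF$ has none in degree $>c+1$.
\end{proof}

\subsection{Perverse sheaves}

Let $\Bbbk$ and $\Lambda$ be as in Theorem \ref{thm: main} (2).
For a separated scheme $X$ of finite type over $\Bbbk$,
let $\pcd(X)$ be the largest $i$ such that $H^{i}(X,P)\ne 0$
for some perverse sheaf $P$ of $\Lambda$-modules, with $\pcd(\emptyset)=-1$.
We have $\pcd(X)\leq\dim X$.
Artin's vanishing theorem says that $\pcd(X)\leq 0$ if $X$ is affine (\cite{BBD} \S 4.1).

\begin{lemma}\label{lem: pcd}
For such $X$, Lemma \ref{lem: cd} holds with $\pcd$ in place of $\cd$.
\end{lemma}

\begin{proof}
(1) The functor $f_{\ast}$ is $t$-exact, so $\pcd(Y)\leq\pcd(X)$.
Let $c=\pcd(X)$.
The functor $H^{c}(X,\cdot)$ is right exact on perverse sheaves,
and is nonzero on some simple one, say $P$.
It suffices to write $P$ as a quotient of $f_{\ast}P'$ with $P'$ perverse.
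The functor $f^{!}$ is left $t$-exact, and we take $P'={}^{p}H^{0}(f^{!}P)$.
Over a dense open subset of the support of $P$,
the map $f$ is a universal homeomorphism followed by a finite \'etale surjection.
There $f^{!}P$ is perverse and nonzero.
So the map $P'\to f^{!}P$ is nonzero.
Its adjoint $f_{\ast}P'\to P$ is then nonzero, hence surjective.

(2) Let $i\colon Z\to X$ and $j\colon U\to X$ be the inclusions, and $P$ be perverse.
Since $j$ is affine, $Rj_{\ast}j^{\ast}P$ is perverse (\cite{BBD} Corollaire 4.1.3).
The triangle
$i_{\ast}i^{!}P\to P\to Rj_{\ast}j^{\ast}P$
shows that $i^{!}P$ lies in perverse degrees $0$ and $1$.
Thus its first term has no cohomology in degree $>\pcd(Z)+1$,
and its third term has none in degree $>0$.
\end{proof}


\section{Cusp forms with prescribed zeros}\label{sec: cusp}

In this section we construct the cusp forms used in the descent.
The goal is Proposition \ref{prop: cusp}.

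\subsection{A positive relation}

\begin{lemma}\label{lem: positive}
Let $k\in\frac{1}{2}\Z$ with $k\geq 5/2$, and let $N$, $m$ be positive integers with $4\mid N$.
There are a prime $\ell\equiv 1\bmod N$ and positive real numbers $b_{0},\dots,b_{s}$ such that
\begin{equation*}
\sum_{j=0}^{s} b_{j}\, c(m\ell^{2j})=0
\end{equation*}
for every cusp form $\sum_{r}c(r)q^{r}$ in $S_{k}(\G_{1}(N))$.
\end{lemma}

\begin{proof}
We put $\kappa=k$ if $k\in\Z$, and $\kappa=2k-1$ otherwise.
The space $S_{k}(\G_{1}(N))$ has a basis $g_{1},\dots,g_{h}$ of forms with character
which are eigenforms of the Hecke operators $T_{\ell}$ (resp.~$T_{\ell^{2}}$ if $k\notin\Z$)
for all primes $\ell\nmid N$.
For almost all $\ell$, the eigenvalue $a_{i}(\ell)$ of $g_{i}$ is
the $\ell$-th coefficient of a fixed cuspidal newform $f_{i}$ of weight $\kappa$.
When $k\notin\Z$, this is the Shimura correspondence \cite{Sh},
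and the cuspidality holds because $k\geq 5/2$.
If moreover $\ell\equiv 1\bmod N$, then $a_{i}(\ell)$ is real,
and $|a_{i}(\ell)|\leq 2\ell^{(\kappa-1)/2}$ by Deligne \cite{De}.

We claim that the primes with $a_{i}(\ell)=\pm 2\ell^{(\kappa-1)/2}$ have density zero.
If $\kappa$ is even, this equality puts $\sqrt{\ell}$ in the coefficient field of $f_{i}$,
which is possible for only finitely many $\ell$.
Let $\kappa\geq 3$ be odd.
If $f_{i}$ has no complex multiplication, we apply Serre's theorem that,
for a fixed polynomial $\varphi$, the primes with $a_{i}(\ell)=\varphi(\ell)$
have density zero (\cite{Se} Th\'eor\`eme 15).
Suppose that $f_{i}$ comes from a Hecke character $\xi$ of an imaginary quadratic field.
Then $a_{i}(\ell)=0$ for inert $\ell$.
For split $\ell=\mathfrak{l}\bar{\mathfrak{l}}$ we have
$a_{i}(\ell)=\xi(\mathfrak{l})+\xi(\bar{\mathfrak{l}})$,
where $\xi(\mathfrak{l})$ generates the ideal $\mathfrak{l}^{\kappa-1}$ in the ring of algebraic integers.
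So $a_{i}(\ell)$ is not divisible by $\ell$.
The claim follows.

By Dirichlet's theorem we can now fix $\ell\equiv 1\bmod N$ such that each polynomial
\begin{equation*}
x^{2}-a_{i}(\ell)x+\ell^{\kappa-1}, \qquad 1\leq i\leq h,
\end{equation*}
has a pair of non-real roots $\alpha_{i}$, $\bar{\alpha}_{i}$.
Write $g_{i}=\sum_{r}c_{i}(r)q^{r}$.
We put $u_{j}=c_{i}(m\ell^{j})$ if $k\in\Z$, and $u_{j}=c_{i}(m\ell^{2j})$ otherwise.
In both cases the formula for the Hecke operator gives
\begin{equation*}
u_{j+2}-a_{i}(\ell)u_{j+1}+\ell^{\kappa-1}u_{j}=0, \qquad j\geq 0.
\end{equation*}
(For $k\notin\Z$ see \cite{Sh} Theorem 1.7.
The term with the Legendre symbol is absent because the index $m\ell^{2j+2}$ is divisible by $\ell$.)
We put $\beta_{i}=\alpha_{i}^{2}$ if $k\in\Z$, and $\beta_{i}=\alpha_{i}$ otherwise.
Then the sequence $j\mapsto c_{i}(m\ell^{2j})$ is
a linear combination of $\beta_{i}^{j}$ and $\bar{\beta}_{i}^{j}$,
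and $\beta_{i}\notin[0,\infty)$.

The monic real polynomial $\Phi(x)=\prod_{i}(x-\beta_{i})(x-\bar{\beta}_{i})$
is positive on $[0,\infty)$.
By P\'olya's theorem \cite{Po}, all coefficients of
\begin{equation*}
(1+x)^{t}\Phi(x)=\sum_{j=0}^{s}b_{j}x^{j}
\end{equation*}
are positive when $t$ is large.
This polynomial vanishes at every $\beta_{i}$ and $\bar{\beta}_{i}$.
Therefore $\sum_{j}b_{j}c_{i}(m\ell^{2j})=0$ for all $i$.
\end{proof}

\begin{proposition}\label{prop: product}
Let $L$ be an even lattice of signature $(2,n)$ with $n\geq 3$.
Let $v\in L$ with $(v,v)<0$, and $M$ be a positive integer.
There are a prime $\ell\nmid M$ and a modular form $F\ne 0$
for a finite-index subgroup of $\OL$ with the following properties:

(1) $F$ vanishes on $\D_{v}$.

(2) Every component of the zero divisor of $F$ is of the form $\D_{w}$,
where $w\in v+ML$ and $(w,w)=\ell^{2j}(v,v)$ for some $j\geq 0$.
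\end{proposition}

\begin{proof}
We use the sublattice $L_{1}=ML$, which has the same orthogonal group as $L$.
Let $\mu$ be the class of $v$ in $L_{1}^{\vee}/L_{1}$, and put $m=-(v,v)/2\in\Z$ and $k=1+n/2$.
We choose a multiple $N$ of $4M$ such that
$g_{\mu}(N\tau)\in S_{k}(\G_{1}(N^{2}))$ for all $g\in S(L_{1})$.
Lemma \ref{lem: positive}, applied with level $N^{2}$ and index $Nm$,
gives a prime $\ell\equiv 1\bmod N^{2}$ and $b_{0},\dots,b_{s}>0$ with
\begin{equation*}
\sum_{j=0}^{s}b_{j}\, c_{g}(m\ell^{2j},\mu)=0 \qquad \text{for all } g\in S(L_{1}).
\end{equation*}
Since $S(L_{1})$ has a basis with rational coefficients,
these linear equations for $(b_{j})$ are defined over $\Q$.
So they have a solution in positive integers.
By Theorem \ref{thm: Borcherds} for $L_{1}$,
a multiple of $\sum_{j}b_{j}H(m\ell^{2j},\mu)$ is the divisor of a modular form $F$.
This gives (2), and (1) holds because $b_{0}>0$.
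\end{proof}

\subsection{Good vectors}

In the rest of this section $L$ has Witt index $2$ and is good at $p$.
We call a vector $v\in V$ of negative norm \textit{good} if
$L_{v}$ again has Witt index $2$ and is good at $p$.
The set of good vectors is preserved by ${\rm O}(L\otimes\Zp)$.

\begin{lemma}\label{lem: good vector}
Let $n\geq 3$.
For every isotropic plane $J\subset V$ there is a good vector $v\in L$ orthogonal to $J$.
\end{lemma}

\begin{proof}
We write $\hat{L}=L\otimes\Z_{p}$ and $\hat{J}=(J\cap L)\otimes\Z_{p}$.
Let us first check that the pairing $\hat{L}\to\Hom(\hat{J},\Z_{p})$ is surjective.
This is clear if $\hat{L}$ is unimodular.
Otherwise $p=2$ and $n$ is odd,
and $\hat{L}=L'\oplus\Z_{2}e$ with $L'$ unimodular and $(e,e)\in 2\Z_{2}^{\times}$.
A primitive vector $x$ with $(x,\hat{L})\subset 2\Z_{2}$ has the form $2y+ue$
with $y\in L'$ and $u\in\Z_{2}^{\times}$.
Then $(x,x)\equiv 2\bmod 4$, so $x\notin\hat{J}$.
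This gives the surjectivity.

Hence $\hat{J}$, together with two vectors dual to a basis of it,
spans a unimodular sublattice of rank $4$.
Its orthogonal complement $W$ is orthogonal to $\hat{J}$, has rank $n-2\geq 1$,
and has the same determinant as $\hat{L}$ up to a unit.
We choose $\hat{v}\in W$ as follows.
\begin{itemize}
\item If $p$ is odd, we take $\hat{v}$ with $(\hat{v},\hat{v})\in\Z_{p}^{\times}$.
\item If $p=2$ and $n$ is odd, then $W=W'\oplus\Z_{2}e'$ with $W'$ unimodular,
and we take $\hat{v}=e'$.
\item If $p=2$ and $n$ is even, we pick $x,y\in W$ with $(x,y)=1$.
One of $x$, $y$, $x+y$ has norm in $2\Z_{2}^{\times}$, and we take it as $\hat{v}$.
\end{itemize}
In the first two cases $\hat{v}^{\perp}\cap\hat{L}$ is unimodular.
In the third case it has odd rank, and its determinant lies in $2\Z_{2}^{\times}$
by \eqref{eqn: det}, which holds over $\Z_{p}$ up to units.

Now we take $v\in L\cap J^{\perp}$ sufficiently close to $\hat{v}$ in the $p$-adic topology.
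Then $(v,v)\ne 0$, and so $(v,v)<0$ because $J^{\perp}$ is negative semi-definite.
By \eqref{eqn: det}, $L_{v}$ is good at $p$.
It has Witt index $2$ since $J\subset v^{\perp}$.
\end{proof}

\subsection{The cusp form}

\begin{proposition}\label{prop: cusp}
Let $\G<{\rm O}^{+}(L\otimes\Zp)$ be an arithmetic group.

(1) If $n=2$, there is a cusp form for $\G$ with no zero on $\D$.

(2) If $n\geq 3$, there is a nonzero cusp form for $\G$ such that
every component of its zero divisor is $\D_{w}$ for a good vector $w$.
\end{proposition}

\begin{proof}
(1) The space $V$ is the sum of two hyperbolic planes,
and $\D$ is the product of two upper half planes.
With $\Delta$ the discriminant function, $F_{0}=\Delta(\tau_{1})\Delta(\tau_{2})$
is a cusp form without zeros for a finite-index subgroup $\G_{0}$ of $\G$.
We take $\prod_{\gamma\in\G_{0}\backslash\G}F_{0}|\gamma$.

(2) Let $J_{1},\dots,J_{h}$ represent the $\G$-orbits of isotropic planes.
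By Lemma \ref{lem: good vector} we find good vectors $v_{i}\in L\cap J_{i}^{\perp}$.
Let $F_{i}$ and $\ell_{i}$ be given by Proposition \ref{prop: product}
for $v_{i}$ and $M=p\cdot\dv(v_{i})$.

We show that every vector $w$ as in Proposition \ref{prop: product} (2) is good.
The vectors $\ell_{i}^{-j}w$ and $v_{i}$ have the same norm.
By Witt's theorem their orthogonal complements in $V$ are isometric,
so $L_{w}$ has Witt index $2$.
Since $\ell_{i}\ne p$, the norms of $w$ and $v_{i}$ have the same $p$-adic valuation.
Since $w\equiv v_{i}$ modulo $p\dv(v_{i})L$, the same holds for $\dv(w)$ and $\dv(v_{i})$.
By \eqref{eqn: det}, $L_{w}$ is good at $p$.

Let $\G_{0}<\G$ be a finite-index subgroup for which all $F_{i}$ are modular.
We put
\begin{equation*}
F=\prod_{i=1}^{h}\ \prod_{\gamma\in\G_{0}\backslash\G}F_{i}|\gamma.
\end{equation*}
This is a modular form for $\G$.
Its zeros are of the required type because $\G$ preserves the set of good vectors.
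It vanishes on each $\D_{v_{i}}$, hence on every boundary curve by \S \ref{ssec: special divisor}.
As these curves are dense in the boundary, $F$ is a cusp form.
\end{proof}


\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}

Let $L$ be of Witt index $2$ and good at $p$,
and let $\cX=\cX(L,K)$ and $\G$ be as in \S \ref{ssec: component}.
We first carry the cusp forms of \S \ref{sec: cusp} over to $\cX$,
and then run the induction.

\subsection{Affine complements}

\begin{lemma}\label{lem: affine}
Let $\cZ\subset\cX$ be a closed subset, possibly empty, which is the closure of its generic fiber.
Suppose that $\cZ(\C)$ is the zero locus of a cusp form for $\G$.
Then $\cX-\cZ$ is affine.
\end{lemma}

\begin{proof}
Let $T=\cZ\cup\partial\cX$.
This is a closed subset of $\cX^{\ast}$,
and it is the closure of its generic fiber $T_{E}$ by \S \ref{ssec: component}.
A power of the given cusp form is a section of some $\omega^{m}$, $m>0$,
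over $\cX^{\ast}_{\C}$ with zero locus $T_{\C}$.
To have zero locus $T$ is a constructible condition
on the affine space $H^{0}(\cX^{\ast}_{E},\omega^{m})$ over $E$.
So such a section exists already over a finite extension of $E$.
Multiplying its conjugates and changing $m$,
we obtain $\sigma\in H^{0}(\cX^{\ast}_{E},\omega^{m})$ with zero locus $T_{E}$.

Every component of the special fiber of $\cX^{\ast}$ has dimension $n\geq 2$,
so none of them lies in $\partial\cX$.
The special fiber of $\cX$ is smooth and irreducible.
Hence the special fiber of $\cX^{\ast}$ has a single generic point $\eta$,
and $p$ is a uniformizer at $\eta$.
After multiplying $\sigma$ by a power of $p$,
we may assume that it generates $\omega^{m}$ at $\eta$.
Then $\sigma$ is regular on the normal scheme $\cX^{\ast}$.
Its zero locus has pure codimension $1$ and does not contain $\eta$,
so it is the closure of $T_{E}$, namely $T$.
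Since $\omega$ is ample and $\cX^{\ast}$ is projective over $O$,
the complement $\cX^{\ast}-T=\cX-\cZ$ is affine.
\end{proof}

\begin{proposition}\label{prop: descent}
(1) If $n=2$, then $\cX$ is affine.

(2) If $n\geq 3$, there are finitely many lattices $L_{i}$ of signature $(2,n-1)$,
each of Witt index $2$ and good at $p$, and a finite morphism
\begin{equation*}
\bigsqcup_{i}\cX(L_{i},K_{i})\longrightarrow\cX
\end{equation*}
whose image has affine complement.
\end{proposition}

\begin{proof}
For (1) we apply Lemma \ref{lem: affine} with $\cZ=\emptyset$,
using Proposition \ref{prop: cusp} (1).

For (2), let $F$ be the cusp form of Proposition \ref{prop: cusp} (2).
Its zero locus in $\G\backslash\D$ is the image of finitely many $\D_{w_{i}}$ with $w_{i}$ good.
We put $L_{i}=L_{w_{i}}$ and take the finite morphisms of Lemma \ref{lem: finite}.
The union $\cZ$ of their images is closed.
It is the closure of its generic fiber, because each $\cX(L_{i},K_{i})$ is flat over $O$.
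As $\cZ(\C)$ is the zero locus of $F$, Lemma \ref{lem: affine} applies.
\end{proof}

\subsection{The induction}

We divide the rest of the proof into four steps.

\begin{step}
We have $\cd(\cX(L,K))\leq n-2$ for all $L$ and $K$ as above.
\end{step}

\begin{proof}
For $n=2$ this is Proposition \ref{prop: descent} (1).
For $n\geq 3$, let $\cZ$ be the image of the morphism in Proposition \ref{prop: descent} (2),
with its reduced structure.
Lemma \ref{lem: cd} and induction on $n$ give
\begin{equation*}
\cd(\cX)\leq\cd(\cZ)+1=\max_{i}\cd(\cX(L_{i},K_{i}))+1\leq n-2. \qedhere
\end{equation*}
\end{proof}

\begin{step}
We have $\cd(\cS_{R})\leq n-2$ for every $\Zp$-algebra $R$.
\end{step}

\begin{proof}
By \S \ref{ssec: component}, Step 1 applies to every component of $\cS_{O}$.
For a quasi-coherent sheaf $\cF$ on $\cS$ we have
$H^{i}(\cS,\cF)\otimes O=H^{i}(\cS_{O},\cF_{O})$,
and $O$ is faithfully flat over $\Zp$.
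Hence $\cd(\cS)\leq n-2$.
Finally, the morphism $\cS_{R}\to\cS$ is affine.
\end{proof}

\begin{step}
We have $\pcd(\cS_{\Bbbk})\leq n-2$.
\end{step}

\begin{proof}
We choose a homomorphism $O\to\Bbbk$.
Finiteness, surjectivity and affineness are preserved by base change,
so Proposition \ref{prop: descent} holds over $\Bbbk$.
We repeat Step 1 with Artin's theorem for $n=2$,
and with Lemma \ref{lem: pcd} in place of Lemma \ref{lem: cd}.
\end{proof}

\begin{step}
Both bounds are attained.
\end{step}

\begin{proof}
Let $\Bbbk$ be an algebraically closed field over $\Zp$.
The boundary of the projective variety $\cS^{\ast}_{\Bbbk}$ has dimension $\leq 1$.
Therefore the intersection $Y$ of two general hyperplane sections
is a smooth projective scheme of dimension $n-2$ contained in $\cS_{\Bbbk}$.
Its canonical sheaf, and the perverse sheaf $\Lambda_{Y}[n-2]$,
have nonzero cohomology in degree $n-2$.
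This proves the sharpness in (2), and also (1) for $R=\Bbbk$.
Any nonzero $R$ maps to such a field $\Bbbk$,
and then $\cd(\cS_{R})\geq\cd(\cS_{\Bbbk})$ because $\cS_{\Bbbk}\to\cS_{R}$ is affine.
\end{proof}

This finishes the proof of Theorem \ref{thm: main}.

\begin{remark}\label{rmk: variants}
By Lemmas \ref{lem: cd} (1) and \ref{lem: pcd},
the theorem passes to finite surjective covers of $\cS$ and to its quotients by finite groups.
This includes the models for ${\rm SO}(L)$,
the coarse spaces at arbitrary level outside $p$,
and the normalizations of $\cS$ in Shimura varieties of deeper level at $p$.
\end{remark}


\section{Formal modular forms and $K3$ surfaces}\label{sec: complements}

\subsection{Proof of Corollary \ref{cor: formal}}

We follow the duality argument of Hartshorne \cite{Ha}, here over the ring $\Zp$.
Let $\Omega$ be the relative canonical sheaf of $\bar{\cS}$, and put
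\begin{equation*}
A^{i}_{m}=H^{i}(\bar{\cS},\, \cE^{\vee}\otimes\Omega(mB)).
\end{equation*}
These are finitely generated $\Zp$-modules with
$\varinjlim_{m}A^{i}_{m}=H^{i}(\cS,\cE^{\vee}\otimes\Omega)$.
By Theorem \ref{thm: main}, this limit vanishes for $i\geq n-1$.
So, for such $i$ and each $m$, the map $A^{i}_{m}\to A^{i}_{m'}$ is zero for large $m'$.

Grothendieck duality gives exact sequences
\begin{equation*}
0\to{\rm Ext}^{1}_{\Zp}(A^{n-i+1}_{m},R)\to H^{i}(\bar{\cS}_{R},\cE(-mB))
\to\Hom_{\Zp}(A^{n-i}_{m},R)\to 0,
\end{equation*}
compatible with the change of $m$.
It follows that the inverse system $H^{i}(\bar{\cS}_{R},\cE(-mB))$ is pro-zero for $i=0,1$.
Since $B$ is flat over $\Zp$, the sequence
\begin{equation*}
0\to\cE(-mB)\to\cE\to\cE/\cE(-mB)\to 0
\end{equation*}
stays exact on $\bar{\cS}_{R}$.
Its cohomology sequence shows that the map from the constant system $H^{0}(\bar{\cS}_{R},\cE)$
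to the system $H^{0}(\bar{\cS}_{R},\cE/\cE(-mB))$ has pro-zero kernel and cokernel.
It is thus an isomorphism of pro-modules, and induces a bijection on the limits. \qed

\subsection{$K3$ surfaces}\label{ssec: K3}

The lattice of polarized $K3$ surfaces of degree $2d$ is
\begin{equation*}
L=2U\oplus 2E_{8}\oplus\langle -2d\rangle,
\end{equation*}
where $U$ is the hyperbolic plane and $E_{8}$ is negative-definite.
It has signature $(2,19)$ and is good at $p$ exactly when $p\nmid d$.
For such $p$, let $\cS'$ be the integral canonical model for ${\rm SO}(L)$,
with sufficiently small level outside $p$.
This is the integral period space.
By Remark \ref{rmk: variants}, $\cS'$ and both of its fibers have cohomological dimension $17$.
Moreover, constructible sheaves of $\Lambda$-modules on $\cS'_{\Bbbk}$
have no cohomology in degree $>36$.

For odd $p$, the period map embeds the moduli space of polarized $K3$ surfaces
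with the corresponding level structure as an open subscheme of $\cS'$ (\cite{MP1}).
For $p>18d+4$, Matsumoto (\cite{Mat} \S 4) proved that every geometric point of $\cS'$
is the period of a quasi-polarized $K3$ surface, just as over $\C$.


\end{document}
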